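\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cyl}{\mathcal{C}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Counting saddle connections in dilation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of saddle connections of any dilation surface grows at
most polynomially with their combinatorial length. The exponent is logarithmic in
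the complexity of the surface, which is the best possible order for a uniform
bound. The proof follows the pattern of the directional foliations from one scale
to the next, and shows that it can only degenerate around a cylinder.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about the number of saddle connections and cylinders of a dilation
surface. Such a surface has no metric, so we fix a triangulation by saddle
connections and call \textbf{length} of a trajectory the number of edges it
crosses. We write $s(L)$ for the number of oriented saddle connections of length at
most $L$. Our main result reads as follows.

\begin{thm}\label{thm:main}
For every dilation surface triangulated by $N$ triangles and every integer
$L\geq 1$,
$$ s(L)\;\leq\; 12N\cdot L^{\,9\log_2(4N)} .$$
The same bound holds for the number of cylinders whose closed geodesics have length
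at most $L$.
\end{thm}

In particular the growth is polynomial on every closed dilation surface. For
translation surfaces, Masur proved both that closed geodesics exist \cite{Mas86}
and that $s(L)$ grows quadratically \cite{Mas88,Mas90}. Boulanger, Ghazouani and
Tahar \cite{BGT} extended the existence theorem to dilation surfaces. They do not
address counting, and we know of no earlier upper bound for general dilation
surfaces other than the obvious exponential one.

\vspace{2mm}
The bound of Theorem~\ref{thm:main} depends neither on the shapes of the triangles
nor on the holonomy. Among bounds of this kind, its exponent has the right order of
magnitude, even for translation surfaces.

\begin{thm}\label{thm:sharp}
For all large enough $N$ and all integers $L$ with $N^2\leq L\leq 2^{\sqrt N}$,
there is a closed translation surface, triangulated by at most $N$ triangles, for
which
$$ s(L)\;\geq\; L^{\frac15\log_2 N}.$$
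\end{thm}

In this range the largest possible value of $s(L)$ is therefore
$L^{\Theta(\log N)}$.

\vspace{2mm}
Theorem~\ref{thm:main} also has a dynamical reading. The rotations of order at most
$n$ have about $n^2$ different periodic itineraries. The next statement controls
the same quantity when one rotates an arbitrary affine interval exchange. By
\cite[Corollary 1.2]{BGT}, such a family has periodic orbits for a dense set of
parameters.

\begin{cor}\label{cor:AIET}
Let $T$ be an affine interval exchange of $\RR/\ZZ$ with $d$ intervals. Consider
the periodic orbits of period at most $n$ of all the maps $x\mapsto T(x)+t$, where
$t\in[0,1)$, that avoid the endpoints of the intervals. These orbits have at most
$24d\,(5dn)^{9\log_2(8d)}$ different cyclic itineraries.
\end{cor}

\subsection{Counting on affine surfaces}

The function $s(L)$ makes sense on any surface glued from triangles by affine maps,
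which leads to the following question.

\begin{problem}\label{pb:growth}
How fast can $s(L)$ grow on an affine surface?
\end{problem}

The best known case is the double of a Euclidean polygon, where saddle connections
are the generalized diagonals of the billiard. Katok proved that their number is
subexponential \cite{Kat87} and asked for explicit estimates
\cite[Problem 3]{Kat04}. Scheglov obtained $O(e^{L^\epsilon})$ for almost every
triangle \cite{Sch}. See \cite{CHT} for the relation with word complexity. These
works rely on the Euclidean metric.

Because Theorem~\ref{thm:main} is uniform, it can be applied to large pieces of the
holonomy cover. This gives an explicit estimate without any metric.

\begin{thm}\label{thm:affine}
Let $\Sigma$ be a triangulated affine surface. Rescale the linear parts of its
gluing maps to have determinant one, and assume that they generate a group with
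polynomial growth of degree at most $\rho$. Then there is $C>0$ such that
$$ s(L)\leq L^{\,9\rho\log_2L+C}\qquad\text{for all } L\geq 2 .$$
In particular, $s(L)\leq e^{O(\log^2L)}$ on every triangulated complex affine
surface.
\end{thm}

Doubles of polygons are complex affine surfaces, so they are covered as a special
case. We do not claim that the estimate is sharp for them.

\subsection{Dilation surfaces vs translation surfaces}

The proofs of the quadratic upper bound \cite{Mas90,EM} use the Teichm\"uller flow
as a clock. On a translation surface, a saddle connection of length $L$ becomes
short after a time about $\log L$, and it is then short for an arc of directions of
size about $L^{-2}$. The bound comes from the finite measure of the circle and from
the finite area of the surface.

Both ingredients fail on a dilation surface. There is no area. Moreover, two saddle
connections that cross a dilation cylinder of multiplier $\lambda>1$ in $n$ and
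$n+1$ turns have directions about $\lambda^{-n}$ apart. The Teichm\"uller flow needs
a time of order $n$, rather than $\log n$, to tell them apart. Measuring angles can
then only give exponential bounds, and the argument has to use nothing but the
cyclic order of directions.

\subsection{Patterns and strategy of proof}

Our argument loosely resembles the way in which \cite{BGT} does without a metric. There the
geodesic flow is treated as a one-parameter family of one-dimensional systems. The
surface is renormalized, and at each scale it is described by a bounded number of
pieces, its Delaunay polygons. One passes to a situation where the pattern formed
by the pieces is constant. The degenerations that remain either feed an induction
or are cyclic, and the cyclic ones contain cylinders.

Our proof has a different clock. For the reason given above, we
use length rather than Teichm\"uller time, and truncated separatrices rather than
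Delaunay polygons. No theorem of \cite{BGT} is used in the proof.

\begin{enumerate}
\item In a given direction, the \emph{pattern at scale $n$} consists of the first
$n$ crossings of the outgoing and incoming separatrices. There are at most $N$
separatrices of each kind, whatever the value of $n$.
\item The directions of the saddle connections of length at most $n$ cut the circle
into at most $s(n)$ arcs. The pattern is constant on each of them.
\item A saddle connection of length between $n$ and $5n/4$ is an outgoing
separatrix overlapping an incoming one. Unless the pair overlaps in many ways, an
arc produces $O(N^2)$ new saddle connections.
\item A pair that overlaps in many ways is the cyclic case: the two separatrices
wind around a cylinder. The number of turns needed to cross a cylinder is
essentially a function of the direction alone. So each cylinder can be paid for
once, rather than once for each arc.
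\end{enumerate}

Thus multiplying the length by $5/4$ multiplies the count by $O(N^2)$, which gives
an exponent of order $\log N$. Section~\ref{sec:overview} states the two key steps,
Propositions~\ref{prop:dichotomy} and~\ref{prop:twist}, and deduces the theorem.
They are proved in Sections~\ref{sec:overlap} and~\ref{sec:twist}.

\vspace{2mm}
Some ingredients come from elsewhere. Cutting a path in the middle while sweeping a
parameter is Gusfield's argument for parametric shortest paths \cite{Gus}. The
example behind Theorem~\ref{thm:sharp} is inspired by the recursive lower bound of
Carstensen for the same problem \cite{Car}. The use of the theorem of Fine and Wilf
\cite{FW} to describe overlaps is standard in combinatorics on words. That a single
direction of a polygonal billiard has polynomial complexity is due to Gutkin and
Troubetzkoy \cite{GT}.

\subsection{What is left open}

We do not determine the growth exponent of an individual dilation surface. The
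examples of Theorem~\ref{thm:sharp} change with $L$, so they do not exclude a
quadratic bound whose constant depends on the surface. Nor do we know whether
Theorem~\ref{thm:affine} can be improved to a polynomial bound for all complex
affine surfaces.

\begin{problem}
Does every closed dilation surface satisfy $s(L)=O(L^2)$?
\end{problem}

\section{Dilation surfaces}\label{sec:dilation}

\subsection{Generalities}

It is convenient to allow surfaces that have a boundary or are disconnected.

\begin{defn}
A \textbf{triangulated affine surface} is given by $N$ non-degenerate triangles of
$\RR^2=\CC$ and a pairing of some of their sides. Two paired sides are glued by an
orientation-preserving affine map of the plane, which sends one onto the other and
places the two triangles on opposite sides of it. The surface is
\begin{itemize}
\item a \textbf{complex affine surface} if all gluing maps are of the form
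$z\mapsto az+b$ with $a\in\CC^*$;
\item a \textbf{dilation surface} if moreover $a$ is always real and positive;
\item a \textbf{translation surface} if $a$ is always equal to $1$.
\end{itemize}
\end{defn}

A \textbf{trajectory} is an oriented straight line, continued across paired sides
by the gluing maps, with no vertex in its interior. A \textbf{saddle connection} is
a trajectory from a vertex to a vertex. A \textbf{closed geodesic} is a periodic
trajectory, and its length is taken over one period. The saddle connections of
length $0$ are the edges, so $s(0)\leq 6N$.

\begin{rem}
Every closed dilation surface in the sense of \cite{BGT} has such a presentation
once finitely many regular points have been marked, see \cite[Section 2]{BGT} and
\cite{DFG}. The new points may cut a saddle connection into pieces, but its first
piece determines it. Theorem~\ref{thm:main} therefore also bounds the number of
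saddle connections of the original surface. A change of triangulation changes
lengths by a bounded factor, up to an additive constant.
\end{rem}

Until the end of Section~\ref{sec:twist}, $\Sigma$ is a dilation surface with $N$
triangles. Every trajectory then has a well-defined direction $\theta\in S^1$.

\subsection{Words}

A \textbf{letter} is a paired side of one of the triangles. A trajectory
\textbf{reads} this letter when it leaves the triangle through the interior of this
side. The sequence of letters read is the \textbf{word} of the trajectory, and
$|W|$ denotes the number of letters of a word $W$.

Let $W$ be a word with $m\geq1$ letters that is read by some trajectory. Using the
gluing maps, we lay out in the plane the $m+1$ triangles that the trajectory
visits. Consecutive triangles meet along segments $E_1,\dots,E_m$, which we call
the \textbf{gates} of $W$. Each gate has a left and a right endpoint. An oriented
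line gives a trajectory reading $W$ if and only if all left endpoints lie strictly
on its left and all right endpoints lie strictly on its right. Indeed such a line
crosses each gate in the forward direction, and consecutive gates are two sides of
one triangle.

A saddle connection of positive length is determined by its word. It joins the
corner opposite to $E_1$ in the first triangle to the corner opposite to $E_m$ in
the last one. Since there are at most $3N2^{i-1}$ words with $i$ letters,
\begin{equation}\label{eq:trivial}
s(m)\leq 6N\cdot 2^m .
\end{equation}

\begin{lem}\label{lem:arc}
The set $I(W)$ of directions of the trajectories reading $W$ is an open arc.
\end{lem}

\begin{proof}
Some line of direction $\theta$ separates the endpoints as required if and only if
$\det(\theta,l-r)>0$ for every left endpoint $l$ and every right endpoint $r$. So
$I(W)$ is a finite intersection of open half-circles.
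\end{proof}

\subsection{Cylinders}\label{sec:cyl}

Let $w$ be a word with $q$ letters and first letter $w_1$, such that $ww_1$ is read
by some trajectory. The gates $E_1$ and $E_{q+1}$ of $ww_1$ are two copies of the
same side $e$. We identify $e$ with $E_1$, and we denote by $h$ the holonomy map
$z\mapsto az+b$, with $a>0$, that sends $E_1$ to $E_{q+1}$.

For a direction $\theta$, let $A_\theta\subset e$ be the set of points at which a
trajectory of direction $\theta$ starts reading $ww_1$. The lines of direction
$\theta$ that read $ww_1$ fill an open strip, so $A_\theta$ is an open interval,
possibly empty. Following the trajectory up to $E_{q+1}$ and applying $h^{-1}$
defines the \textbf{return map}
$$\varphi_\theta:A_\theta\longrightarrow e .$$
It is affine, and it is increasing because it preserves left and right.

The closed geodesics reading $w$ correspond to the points $x\in e$ for which the
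segment $[x,h(x)]$ reads $ww_1$. Let $B_w$ be the set of these points. It is
defined by sign conditions on the functions $x\mapsto\det(h(x)-x,\,p-x)$, where $p$
is an endpoint of a gate. These functions are affine on $e$, since $E_1$ and
$E_{q+1}$ are parallel. Hence $B_w$ is an open interval. When it is not empty, the
corresponding family of closed geodesics is an oriented \textbf{cylinder}.

Oriented cylinders thus correspond to the words of closed geodesics, up to cyclic
permutation. We choose one word for each oriented cylinder and call $\Cyl$ the
resulting set. These words are primitive, that is, they are not proper powers,
because every periodic point of an increasing map is a fixed point.

\begin{lem}\label{lem:square}
If $w$ is primitive and some trajectory reads $www_1$, then $w$ is the word of a
closed geodesic.
\end{lem}

\begin{proof}
There are a direction $\theta$ and a point $x_0\in A_\theta$ such that
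$x_1=\varphi_\theta(x_0)$ belongs to $A_\theta$. If $x_0=x_1$ we are done.
Otherwise, the parallel segments $[x,h(\varphi_\theta(x))]$, for $x$ between $x_0$
and $x_1$, all read $ww_1$. They fill a trapezoid with vertices $x_0$, $x_1$,
$h(\varphi_\theta(x_1))$ and $h(x_1)$. The gates cut this trapezoid along disjoint
segments, each of which joins the two extreme trajectories. Its diagonal
$[x_1,h(x_1)]$ therefore reads $ww_1$ as well, and so $x_1\in B_w$.
\end{proof}

\begin{lem}\label{lem:cylcount}
For every $q\geq 1$, the number $c(q)$ of words $w\in\Cyl$ with $|w|\leq q$ is at
most $s(q)$.
\end{lem}

\begin{proof}
Let $w\in\Cyl$ and let $b$ be the left endpoint of $B_w$. We have $h(b)\neq b$.
Otherwise $E_1$ and $E_{q+1}$, where $q=|w|$, would lie on one line, which a
trajectory cannot cross twice.

The segments $[x,h(x)]$ with $x\in B_w$ are pairwise disjoint, since they lie on
parallel lines or on rays issued from the fixed point of $h$. As $x\to b$ they
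converge to $[b,h(b)]$ from the right. The limit contains an endpoint of a gate,
because $b\notin B_w$. In $\Sigma$ it is thus a closed chain of saddle connections,
each of length at most $|w|$, with an angle $\pi$ on the right at each vertex.
Choose one of them and call it $\sigma_w$.

The whole chain is recovered from $\sigma_w$ by turning repeatedly through an angle
$\pi$ on the right. A curve that follows the chain slightly to its right reads
$www\cdots$. As $w$ is primitive, $\sigma_w$ determines $w$ up to cyclic
permutation. The map $w\mapsto\sigma_w$ is therefore injective on $\Cyl$.
\end{proof}

\section{Patterns}\label{sec:patterns}

Fix an integer $n\geq1$. Let $D_n\subset S^1$ be the set of directions of the
oriented saddle connections of length at most $n$. It contains the directions of
the edges and is invariant under $\theta\mapsto-\theta$.

\begin{defn}
A \textbf{cell at scale $n$} is a connected component of $S^1\setminus D_n$.
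\end{defn}

The set $D_n$ has at most $s(n)$ elements, so there are at most $s(n)$ cells.

A corner of a triangle is \textbf{outgoing} for $\theta$ if the ray of direction
$\theta$ issued from it enters the interior of the triangle. It is
\textbf{incoming} for $\theta$ if it is outgoing for $-\theta$. For any $\theta$, a
triangle has at most one corner of each kind. This has two consequences.
\begin{itemize}
\item Any given direction contains at most $N$ oriented saddle connections of
positive length.
\item The outgoing and incoming corners are the same for all directions of a cell,
and there are at most $N$ of each kind.
\end{itemize}
The next lemma says that the pattern is constant on a cell.

\begin{lem}\label{lem:pattern}
Consider saddle connections of length greater than $n$ whose directions lie in one
cell $J$ at scale $n$. Those that start at a given corner all have the same first
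$n$ letters. Those that end at a given corner all have the same last $n$ letters.
\end{lem}

\begin{proof}
Let $u$ be the word formed by the first $n$ letters of one of them, which starts at
the corner $c$. The set $U$ of directions in which the ray issued from $c$ reads
$u$ is open and meets $J$. We claim that $J\subset U$.

If not, $J$ contains a boundary point $\theta$ of $U$. In the layout of $u$, the
ray from $c$ of direction $\theta$ meets every closed gate. The point $c$ is not on
the line of any gate, so these intersections are transverse. Since
$\theta\notin U$, one of them is an endpoint of a gate. Stopping at the first such
endpoint gives a saddle connection of direction $\theta$ and length less than $n$.
This contradicts $\theta\notin D_n$.

The second statement follows by reversing the orientation.
\end{proof}

\section{Overview of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

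We argue by induction on the length. To pass from scale $n$ to scale $5n/4$, we
sort the new saddle connections according to their cell and to the corners at which
they start and end. We first describe the configuration in which one class can be
large.

\begin{defn}\label{def:twist}
Let $w\in\Cyl$. Saddle connections $\sigma_1,\dots,\sigma_r$ form a \textbf{twist
family around $w$} if their words can be written
$$X\,w^{j_1}\,Y,\quad\dots,\quad X\,w^{j_r}\,Y\qquad\text{with }
1\leq j_1<\dots<j_r,$$
where $X$ does not end with $w$, and $Y$ begins with $w_1$ but not with $ww_1$.
\end{defn}

The first key step says that nothing else can happen. It is proved in
Section~\ref{sec:overlap}.

\begin{prop}\label{prop:dichotomy}
Let $J$ be a cell at scale $n$ and let $c,c'$ be two corners. Consider the saddle
connections from $c$ to $c'$ with direction in $J$ and length in $(n,5n/4]$. Either
there is at most one, or they form a twist family around a word $w\in\Cyl$ with
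$|w|\leq n/4$.
\end{prop}

A twist family may have about $n/|w|$ members. Using this bound in every cell would
cost a factor $n$ at each step, and the result would not be polynomial. The second
key step, proved in Section~\ref{sec:twist}, charges the members of the family to
directions that depend on $w$ alone.

\begin{prop}\label{prop:twist}
Let $\sigma_1,\dots,\sigma_r$ be a twist family around $w$ whose directions lie in
an arc $J$. Then, for at least $r-2$ integers $j\in[1,j_r]$, the arc $J$ contains an
endpoint of $I(w^jw_1)$.
\end{prop}

Together the two propositions give the following recursion.

\begin{lem}\label{lem:recursion}
For every $n\geq1$,
$$ s(\lfloor 5n/4\rfloor)\;\leq\;4N^2s(n)+4N^2n\sum_{w\in\Cyl,\ |w|\leq n}
\frac1{|w|}\ .$$
\end{lem}

\begin{proof}
We count the saddle connections of length in $(n,5n/4]$. At most $Ns(n)$ of them
have their direction in $D_n$. The others have their direction in a cell.

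For a cell $J$ and a word $w\in\Cyl$, let $e_w(J)$ be the number of integers
$1\leq j\leq 2n/|w|$ such that $J$ contains an endpoint of $I(w^jw_1)$. By
Lemma~\ref{lem:arc} each of these sets has at most two endpoints. The cells are
disjoint, so
$$\sum_J e_w(J)\leq \frac{4n}{|w|}\ .$$
In a twist family of saddle connections of length at most $5n/4$ we have
$j_r\leq 2n/|w|$. By Propositions~\ref{prop:dichotomy} and~\ref{prop:twist}, a cell
$J$ and a pair of corners thus account for at most
$$2+\sum_{w\in\Cyl,\ |w|\leq n}e_w(J)$$
saddle connections. There are at most $N^2$ pairs of corners for each cell, and at
most $s(n)$ cells. Summing, we obtain
$$ s(\lfloor 5n/4\rfloor)\leq (1+N+2N^2)\,s(n)
+N^2\sum_{w\in\Cyl,\ |w|\leq n}\frac{4n}{|w|}\ ,$$
and $1+N+2N^2\leq 4N^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $A=12N$ and $\alpha=9\log_2(4N)\geq18$. We prove that $s(m)\leq Am^\alpha$ by
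induction on $m\geq1$. For $m\leq14$ this follows from \eqref{eq:trivial}, since
$2^{m-1}\leq m^{18}$ in this range.

Let $m\geq15$ and put $n=\lfloor 6m/7\rfloor$, so that $n<m\leq 5n/4$. By
Lemma~\ref{lem:cylcount} and the induction hypothesis, $c(q)\leq Aq^\alpha$ for
$1\leq q\leq n$. Summation by parts gives
$$\sum_{w\in\Cyl,\ |w|\leq n}\frac1{|w|}
=\frac{c(n)}{n}+\sum_{q=1}^{n-1}\frac{c(q)}{q(q+1)}\leq 2An^{\alpha-1}.$$
Lemma~\ref{lem:recursion} now yields
$$ s(m)\leq 12N^2An^\alpha\leq 12N^2\,(6/7)^\alpha\,Am^\alpha .$$
Since $(7/6)^9>4$, we have $(7/6)^\alpha>16N^2$, and the induction is complete. The
bound on cylinders follows from Lemma~\ref{lem:cylcount}.
\end{proof}

\section{Overlapping separatrices (Proof of Proposition~\ref{prop:dichotomy})}
\label{sec:overlap}

A word $z$ has \textbf{period} $p$ if any two of its letters at distance $p$ agree.
Equivalently, its prefix and its suffix with $|z|-p$ letters are equal. We use the
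following form of the theorem of Fine and Wilf \cite{FW}: \emph{a word with periods
$p$ and $q$ and with at least $p+q$ letters has period $\gcd(p,q)$}.

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
Assume that there are $r\geq2$ saddle connections as in the statement, with words
$W_1,\dots,W_r$. By Lemma~\ref{lem:pattern}, these words have a common prefix $u$
and a common suffix $v$, both with $n$ letters. As $|W_i|\leq 2n$, the word $W_i$
is determined by the number $m_i=|W_i|$. These numbers are therefore distinct, and
we order them so that
$$ n<m_1<\dots<m_r\leq 5n/4 .$$
Set $p_i=m_i-m_1$, so that $p_i<n/4$.

\vspace{2mm}
\emph{The overlap is periodic.} Let $z$ be the part of $W_1$ that is common to its
prefix $u$ and its suffix $v$. It has $2n-m_1\geq 3n/4$ letters, and we may write
$u=u'z$ and $v=zv'$. In $W_i$, the words $u$ and $v$ overlap along $|z|-p_i$
letters. This overlap is a suffix of $u$, hence of $z$. It is also a prefix of $v$,
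hence of $z$. So $z$ has period $p_i$ for each $i\geq2$.

Let $q$ be the least period of $z$. Then $q\leq p_2<n/4$, and $q+p_i\leq|z|$. By
the theorem of Fine and Wilf and the minimality of $q$, every $p_i$ is a multiple
of $q$.

\vspace{2mm}
\emph{It winds around a cylinder.} The first $q$ letters of $z$ form a primitive
word, again by minimality of $q$. Since $|z|\geq 3q$, the word $z$ contains $www_1$
for every cyclic permutation $w$ of this primitive word. By Lemma~\ref{lem:square},
one of these cyclic permutations belongs to $\Cyl$. From now on $w$ denotes that
one.

\vspace{2mm}
\emph{The words differ by turns around this cylinder.} We have $W_i=u'z_iv'$, where
$z_i$ has $|z|+p_i$ letters and admits $z$ both as a prefix and as a suffix. These
two copies of $z$ overlap along $|z|-p_i\geq q$ letters, so $z_i$ has period $q$.
Thus $z_i$ is obtained from $z$ by inserting $w^{p_i/q}$ in front of any occurrence
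of $ww_1$.

Fix such an occurrence in $z$. Extend it inside $W_1$ by whole copies of $w$, as
far as possible in both directions. This gives $W_1=Xw^{j_1}Y$, with $j_1\geq1$ and
with $X,Y$ as in Definition~\ref{def:twist}. It follows that $W_i=Xw^{j_i}Y$ with
$j_i=j_1+p_i/q$.
\end{proof}

\section{Crossing a cylinder (Proof of Proposition~\ref{prop:twist})}
\label{sec:twist}

The point is that, in a given direction, all the trajectories that start winding
around a cylinder and later stop make nearly the same number of turns. This is a
general property of increasing maps.

\begin{lem}\label{lem:orbit}
Let $A\subset\RR$ be an interval and let $\varphi:A\to\RR$ be continuous and
strictly increasing. Suppose that $\varphi$ has an orbit $x_0,\dots,x_j$ with
$j\geq1$, $x_0\notin\varphi(A)$ and $x_j\notin A$. Then every orbit
$y_0,\dots,y_k$ of $\varphi$ satisfies $k\leq j+1$.
\end{lem}

\begin{proof}
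We have $x_0\neq x_1$, because $x_0\notin\varphi(A)$. By symmetry we may assume
that $x_0<x_1$, and then $x_0<x_1<\dots<x_j$. The interval $A$ contains $x_{j-1}$
but not $x_j$, so it lies to the left of $x_j$. The interval $\varphi(A)$ contains
$x_1$ but not $x_0$, so it lies to the right of $x_0$.

Suppose that $k\geq j+2$. Then $y_1>x_0$, and applying $\varphi$ $j$ times gives
$y_{j+1}>x_j$. This is impossible, since $y_{j+1}\in A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
Let $\theta_i$ be the direction of $\sigma_i$, and let $\varphi_\theta$ be the
return map of $w$ defined in Section~\ref{sec:cyl}. A direction $\theta$ belongs to
$I(w^jw_1)$ if and only if $\varphi_\theta$ has an orbit $y_0,\dots,y_j$.

The word of $\sigma_1$ is $Xw^{j_1}Y$. Consider the points of $e$ at which
$\sigma_1$ reads the first letter of each of the $j_1$ copies of $w$, and then the
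first letter of $Y$. They form an orbit $x_0,\dots,x_{j_1}$ of
$\varphi_{\theta_1}$. The trajectory of direction $\theta_1$ through these points
is $\sigma_1$ itself. As $X$ does not end with $w$, the point $x_0$ is not in the
image of $\varphi_{\theta_1}$. As $Y$ does not begin with $ww_1$, the point
$x_{j_1}$ is not in its domain. Lemma~\ref{lem:orbit} then shows that
$$\theta_1\notin I(w^jw_1)\quad\text{for all } j\geq j_1+2 .$$
On the other hand $\sigma_r$ reads $w^{j_r}w_1$, so
$$\theta_r\in I(w^jw_1)\quad\text{for all } j\leq j_r .$$
For $j_1+2\leq j\leq j_r$, the connected set $J$ thus meets both $I(w^jw_1)$ and its
complement. Hence it contains an endpoint of this arc. The number of such integers
$j$ is at least $j_r-j_1-1\geq r-2$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Covers and suspensions (Proof of Theorem~\ref{thm:affine} and
Corollary~\ref{cor:AIET})}\label{sec:consequences}

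\subsection{Holonomy covers}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Let $G_L\subset SL(2,\RR)$ be the set of products of at most $L$ rescaled linear
parts of gluing maps or of their inverses. By assumption $|G_L|\leq C_1L^\rho$ for
some constant $C_1$.

We build a surface $\Sigma_L$ from one copy $(\Delta,g)$ of the triangle $g\Delta$
for each triangle $\Delta$ of $\Sigma$ and each $g\in G_L$. Suppose that a side of
$\Delta$ is glued to a side of $\Delta'$ by a map $f$ whose rescaled linear part is
$M$. If $g$ and $g'=gM^{-1}$ both belong to $G_L$, we glue the corresponding sides
of $(\Delta,g)$ and $(\Delta',g')$ by $g'\circ f\circ g^{-1}$. The linear part of
this map is a positive multiple of the identity. So $\Sigma_L$ is a dilation
surface, possibly with boundary, made of $N_L\leq C_1NL^\rho$ triangles.

A saddle connection of $\Sigma$ of length at most $L$ that starts in $\Delta$ lifts
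to a saddle connection of $\Sigma_L$ of the same length that starts in
$(\Delta,\mathrm{Id})$. Distinct saddle connections have distinct lifts.
Theorem~\ref{thm:main} applied to $\Sigma_L$ gives, for a suitable $C$,
$$ s(L)\leq 12N_L\,L^{9\log_2(4N_L)}\leq L^{9\rho\log_2L+C}.$$
For a complex affine surface the rescaled linear parts are rotations. They generate
a finitely generated abelian group, which has polynomial growth.
\end{proof}

\subsection{Suspensions}\label{sec:suspension}

An \textbf{affine interval exchange} with $d$ intervals is a bijection $T$ of
$\RR/\ZZ$ that is affine and increasing on each of $d$ half-open intervals
partitioning the circle. Its \textbf{suspension} $\Sigma_T$ is obtained from
$\RR/\ZZ\times[0,1]$ by gluing $(x,1)$ to $(T(x),0)$. The vertices are the
endpoints of the intervals on the top and of their images on the bottom. This is a
closed dilation surface, and it is a translation surface if all the slopes of $T$
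equal $1$.

A trajectory of direction $(t,1)$ that leaves the bottom at $x$ reaches the top at
$x+t$ and starts again from the bottom at $T(x+t)$. We call this a
\textbf{passage}.

\begin{lem}\label{lem:suspension}
The surface $\Sigma_T$ has a triangulation by $2d$ triangles whose horizontal edges
are the intervals of $T$, and such that a passage with $0\leq t<1$ crosses at most
$5d$ edges.
\end{lem}

\begin{proof}
Cut the annulus along a segment that joins a bottom vertex to a top vertex with
horizontal displacement in $[0,1)$. Triangulate the resulting parallelogram by
segments joining bottom vertices to top vertices. We get $2d$ triangles and $2d$
non-horizontal edges, each with horizontal displacement in $[-1,2)$. This
displacement differs from $t$ by less than $2$, so a passage crosses each such edge
at most twice. It also crosses one horizontal edge, and $4d+1\leq5d$.
\end{proof}

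\begin{proof}[Proof of Corollary~\ref{cor:AIET}]
The points at which a trajectory of direction $(t,1)$ reaches the top form an orbit
of $x\mapsto T(x)+t$. A periodic orbit as in the statement thus gives a closed
geodesic of $\Sigma_T$ of length at most $5dn$, whose word determines the itinerary
of the orbit. By Lemma~\ref{lem:cylcount} there are at most $s(5dn)$ such words. We
conclude by Theorem~\ref{thm:main} with $N=2d$.
\end{proof}

\section{Surfaces with many saddle connections (Proof of
Theorem~\ref{thm:sharp})}\label{sec:sharp}

We construct an interval exchange for which the trajectory issued from one vertex
reads the digits of its own slope. It reads one new digit, with $K$ possible
values, each time the number of passages doubles.

\begin{prop}\label{prop:example}
For all integers $K\geq2$ and $H\geq1$, there is a closed translation surface with
at most $6KH$ triangles such that
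$$ s\big(15KH\cdot2^H\big)\geq K^H-1 .$$
\end{prop}

\subsection{The interval exchange}

Put
$$\epsilon=\frac1{200K},\qquad a_i=2^{i-1}\epsilon^i,\qquad b_i=4Ka_i ,$$
so that $a_{i+1}=a_i/(100K)$ and $b_1=1/50$. For $1\leq i\leq H$ and $0\leq k<K$,
let $P_{i,k}$ and $Q_{i,k}$ be the intervals of radius $a_i/4$ centred respectively
at
$$ p_{i,k}=b_1+\dots+b_{i-1}+ka_i\qquad\text{and}\qquad q_{i,k}=b_i-ka_i .$$

The intervals $P_{i,k}$ have pairwise disjoint closures. For fixed $i$ their
centres are $a_i$ apart, and they all lie to the left of
$b_1+\dots+b_{i-1}+Ka_i$, while those with a larger index $i$ lie to the right of
this point. The intervals $Q_{i,k}$ also have pairwise disjoint closures. For fixed
$i$ their centres are $a_i$ apart and they lie in $[3Ka_i,5Ka_i]$, and these ranges
are disjoint for different $i$. All the intervals are contained in $(-1/10,1/10)$,
and we regard them as subsets of $\RR/\ZZ$.

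Let $T$ translate $P_{i,k}$ onto $Q_{i,k}$. The complement of the $P_{i,k}$ and the
complement of the $Q_{i,k}$ each consist of $KH$ arcs, with the same total length.
We can therefore complete $T$ to an interval exchange with slopes $1$, using at
most $2KH-1$ more intervals. The point $0$ lies in no $Q_{i,k}$, and one more cut
makes $(0,0)$ a vertex of $\Sigma_T$. In the end $T$ has $d\leq3KH$ intervals.

\subsection{Reading the digits}

Choose digits $k_1,\dots,k_H\in\{0,\dots,K-1\}$ and set
$$ r_i=\sum_{j=i+1}^{H}k_j\epsilon^j\quad(0\leq i\leq H),\qquad t=r_0\in[0,1).$$
For $1\leq i\leq H$ define
$$ y_i=q_{i,k_i}+2^{i-1}r_i .$$
We have $0\leq r_i\leq K\epsilon^{i+1}$. Hence $2^{i-1}r_i\leq a_i/200$ and
$0\leq y_i\leq5Ka_i$, which gives
\begin{equation}\label{eq:small}
0\leq 2^{i-1}r_i+\sum_{j>i}y_j\leq\frac{a_i}{200}+\frac{a_i}{10}<\frac{a_i}{4}\ .
\end{equation}
We also have
\begin{equation}\label{eq:telescope}
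t+\sum_{j<i}(y_j-b_j)=2^{i-1}r_{i-1}=k_ia_i+2^{i-1}r_i .
\end{equation}
The second equality holds by definition. The first is clear for $i=1$. It passes
from $i$ to $i+1$ because adding $y_i-b_i=-k_ia_i+2^{i-1}r_i$ to the right-hand
side gives $2^ir_i$.

For $0\leq m<2^H$, write $m=\sum_{j=1}^H f_j2^{j-1}$ with $f_j\in\{0,1\}$, and put
$x_m=\sum_j f_jy_j$. In particular $x_0=0$.

\begin{lem}\label{lem:counter}
Let $m<2^H-1$ and let $i$ be the least index with $f_i=0$. Then $x_m+t$ lies in the
interior of $P_{i,k_i}$, and $T(x_m+t)=x_{m+1}$.
\end{lem}

\begin{proof}
We have $f_j=1$ for $j<i$, so \eqref{eq:telescope} gives
$$ x_m+t=p_{i,k_i}+2^{i-1}r_i+\sum_{j>i}f_jy_j .$$
By \eqref{eq:small}, this point is interior to $P_{i,k_i}$. Its image is
$$ q_{i,k_i}+2^{i-1}r_i+\sum_{j>i}f_jy_j=y_i+\sum_{j>i}f_jy_j ,$$
which is $x_{m+1}$ by the rule for adding $1$ in base $2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
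By Lemma~\ref{lem:counter}, the trajectory issued from the vertex $(0,0)$ in the
direction $(t,1)$ meets no other vertex during its first $2^H-1$ passages. For
$m=2^{i-1}-1$ it crosses $P_{i,k_i}$. The $K^H$ choices of digits thus give $K^H$
values of $t$ for which the sequences of intervals crossed are all different.

This sequence is locally constant in $t$ as long as no vertex is met. Between two
consecutive values of $t$ there is therefore one for which the trajectory meets a
vertex within $2^H-1$ passages. We obtain $K^H-1$ saddle connections with distinct
directions. By Lemma~\ref{lem:suspension}, the surface has $2d\leq6KH$ triangles
and these saddle connections have length at most $5d\cdot2^H\leq15KH\cdot2^H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $K=\lfloor\sqrt N/6\rfloor$ and $H=\lfloor\log_2(L/3N)\rfloor$. Since
$L\leq2^{\sqrt N}$, we have $H\leq\sqrt N$. Hence $6KH\leq N$, and
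$15KH\cdot2^H\leq3N\cdot2^H\leq L$. Since $L\geq N^2$, for large $N$ we have
$$\log_2(K^H)\geq\Big(\tfrac12\log_2L-3\Big)\Big(\tfrac12\log_2N-4\Big)
\geq\tfrac15\log_2L\,\log_2N+1 .$$
The surface of Proposition~\ref{prop:example} therefore satisfies
$s(L)\geq K^H-1\geq L^{\frac15\log_2N}$.
\end{proof}

\begin{rem}
With $K=8$, Proposition~\ref{prop:example} gives translation surfaces with at most
$48H$ triangles for which $\sup_L s(L)/L^2$ is at least a constant times $2^H/H^2$.
So the constant in Masur's upper bound, written for the combinatorial length, can
be exponentially large in the number of triangles.
\end{rem}

\end{document}
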